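\documentclass[reqno]{amsart}
\usepackage{amsthm, amsmath, amsfonts, amssymb, enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PZ}{\mathcal{P}_{\Z}}
\newcommand{\vep}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\nms}[1]{\| #1 \|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\keywords{Weyl sums, Vinogradov's mean value theorem, efficient congruencing, subconvexity}
\subjclass[2020]{Primary 11L15; Secondary 11P55, 42B15}

\title[Large values of Weyl sums]{Large values of Weyl sums: a power saving beyond Vinogradov's mean value theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
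\begin{abstract}
The main conjecture in Vinogradov's mean value theorem bounds the measure of the set where a Weyl sum of degree $k$ is large. For the parabola this bound is sharp at every height. We show that for every $k \geq 3$ it can be improved by a power at every height above $N^{1/2+\eta}$. As a consequence we obtain the asymptotic formula for inhomogeneous Vinogradov systems at the critical exponent, with a power saving. For $k \geq 4$ this formula was known only under Wooley's extended main conjecture. The proof combines a congruencing argument at one prime with a rigidity argument that uses many primes at once.
\end{abstract}

\maketitle

\section{Introduction}
For $k \geq 2$ and a real polynomial $P(t) = \alpha_1 t + \cdots + \alpha_k t^k$, let
$$f(P) := \sum_{1 \leq n \leq N} e(P(n)), \qquad D := \frac{k(k+1)}{2},$$
where $e(x) := e^{2\pi i x}$. We identify $P$ with its coefficient vector $\alpha \in \T := (\R/\Z)^k$ and write $|E|$ for the measure of $E \subset \T$. The main conjecture in Vinogradov's mean value theorem was proved by Wooley \cite{cubic, nested} using efficient congruencing and by Bourgain, Demeter and Guth \cite{bdg} using decoupling. It states that
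\begin{equation}\label{vmvt}
\int_{\T} |f|^{2D} \ll_{\vep} N^{D + \vep}.
\end{equation}
It follows that for $0 < b \leq 1$,
\begin{equation}\label{cheb}
|\{P : |f(P)| \geq bN\}| \ll_{\vep} N^{-D+\vep} b^{-2D}.
\end{equation}

For the parabola, all that can be improved here is the factor $N^{\vep}$. Indeed, the arcs around rationals with denominator about $b^{-2}$ show that $N^{-3}b^{-6}$ is the right order at every height above $N^{1/2+\eta}$. Li \cite{li} quantified the loss, for arbitrary coefficients, by translating efficient congruencing into decoupling. Guth, Maldague and Wang \cite{gmw} reduced it to a power of $\log N$, and Deng, Fan, Guo, Guo and Luo \cite{dfggl} recently obtained the sharp weak and strong $L^6$ estimates.

For $k \geq 3$ the exponent itself should be wrong. Wooley's extended main conjecture \cite[Conjecture 8.1]{inhom} implies that $b^{-2D}$ can be replaced by $b^{-D-2}$ when $b \geq N^{-1/2+\eta}$. Improvements are available when $b$ is so large that a Weyl-type inequality places $P$ on a major arc (see for example \cite{bcs}). Below that range we know of no earlier improvement by a power of $N$, and \eqref{cheb} is the input in the metric theory of large Weyl sums \cite{cs}.

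There is a reason for this. Efficient congruencing and decoupling both allow arbitrary $l^2$ coefficients, and in that generality \eqref{cheb} is sharp at every height and in every degree. To see this, take the coefficients $m^{1/2}1_{m \mid n}$ with $m \approx b^{-2}$. An improvement must therefore use that the coefficients are constant, and it must break down when $k = 2$. Our main result is such an improvement.

\begin{thm}\label{main}
Let $k \geq 3$ and $\eta > 0$. There is $\delta = \delta(k, \eta) > 0$ such that for all $N \geq 1$ and $N^{-1/2+\eta} \leq b \leq 1$,
$$|\{P : |f(P)| \geq bN\}| \ll_{k, \eta} N^{-D} b^{-2D + \delta}.$$
\end{thm}

One cannot take $\eta = 0$, since $|f| \gg N^{1/2}$ on a set of measure $\gg 1$. The number $\delta$ is effective but very small. Theorem \ref{main} says that away from the major arcs, the critical mean value cannot concentrate on a small set.

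\begin{cor}\label{small}
Let $k \geq 3$ and $\eta > 0$. There is $\delta = \delta(k, \eta) > 0$ such that if $\mathfrak{B} \subset \T$ is measurable, $|\mathfrak{B}| \leq N^{-\eta}$, and $|f| \leq N^{1-\eta}$ on $\mathfrak{B}$, then
$$\int_{\mathfrak{B}} |f|^{2D} \ll_{k, \eta} N^{D - \delta}.$$
\end{cor}

This is enough to run the circle method past square root cancellation. For $h \in \Z^k$, let $J(N; h)$ be the number of integer solutions of
$$\sum_{i = 1}^{D} (x_i^j - y_i^j) = h_j \quad (1 \leq j \leq k), \qquad 1 \leq x_i, y_i \leq N.$$
For a rational polynomial $P$, let $S(P)$ be the mean of $e(P(n))$ over a period. The singular series and the singular integral are
\begin{align*}
\mathfrak{S}(h) &:= \sum_{\alpha \in (\mathbb{Q}/\Z)^k} |S(P)|^{2D} e(-\alpha \cdot h),\\
\mathfrak{J}(h) &:= \int_{\R^k} \Big|\int_0^1 e(P(t))\, dt\Big|^{2D} e\Big(-\sum_j \alpha_j h_j N^{-j}\Big)\, d\alpha.
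\end{align*}

\begin{thm}\label{asymp}
Let $k \geq 3$. There is $\delta = \delta(k) > 0$ such that
\begin{equation}\label{formula}
J(N; h) = \mathfrak{S}(h)\mathfrak{J}(h)N^{D} + O(N^{D - \delta})
\end{equation}
uniformly for all $h \in \Z^k$ with $(h_1, \ldots, h_{k-1}) \neq 0$. Moreover, for each $\eta > 0$, formula \eqref{formula} holds for all but at most $N^{\eta}$ vectors $h \in \Z^k$, with $\delta$ and the implied constant now depending on $\eta$.
\end{thm}

Brandes and Hughes \cite{bh} obtained subconvex upper bounds for such systems with fewer variables. At the critical exponent, Wooley \cite{inhomcubic} proved an asymptotic formula for $k = 3$ when $h_1 \neq 0$, and also when $h_2 \neq 0$ and $N$ is large in terms of $h_2$. For general $k$ he obtained the formula for fixed $h$, with error $o(N^D)$, assuming the extended main conjecture \cite[Theorem 1.4]{inhom}. Theorem \ref{asymp} removes this assumption.

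Our argument gives no information at heights $N^{1/2 + o(1)}$. In particular, it does not remove the $\vep$ from \eqref{vmvt}. Nor does it give the conjectured formula for $h = 0$, which has an extra term coming from the diagonal solutions.

\subsection{More notation and standard estimates}
From now on $k \geq 3$ and $D' := D - k$. Estimates containing $\vep$ hold for every $\vep > 0$. Let $\cP$ be the space of real polynomials of degree at most $k$ modulo constants, and let $\PZ$ be the lattice of those with integer coefficients, so that $\T = \cP/\PZ$. The \emph{denominator} of a rational polynomial is the least common denominator of its nonconstant coefficients.

For $T \geq 1$ put $\nms{P}_T := \max_j T^j|\alpha_j|$, and let $O_T(A)$ denote an element of $\cP$ with $\nms{\cdot}_T \ll A$. We partition $\T$ into boxes whose $j$-th side is $1/\lceil T^j \rceil$ and call these \emph{$T$-cells}. Each has measure $\asymp T^{-D}$. If $d > 0$ and $|r| \ll T$, then $\nms{P(d\cdot + r)}_{T/d} \asymp \nms{P}_T$ for $P \in \cP$. For integers $d \geq 1$ and $r$, the map $P \mapsto P(d \cdot + r)$ is a measure preserving endomorphism of $\T$. Its kernel has order $d^D$ and lies in
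$$B_d := d^{-k}\PZ/\PZ.$$

For a finite set of integers $I$ let $f_I(P) := \sum_{n \in I} e(P(n))$. With $I$ ranging over intervals, define
$$f_T^*(P) := \max_{I \subset [-T, T]} |f_I(P)|, \qquad E_T(b) := \{P : f_T^*(P) \geq bT\}.$$
Partial summation gives
\begin{equation}\label{stable}
f_T^*(P + O_T(1)) \asymp f_T^*(P).
\end{equation}
Every interval in $[-T, T]$ is a disjoint union of $O(\log 2T)$ dyadic intervals. Hence \eqref{vmvt} and \eqref{stable} show that
\begin{equation}\label{cells}
E_T(b) \text{ meets } \ll T^{\vep}b^{-2D} \text{ of the $T$-cells.}
\end{equation}

Let $\mathfrak{M}(Q)$ be the set of $P = P^* + \omega$ where $P^*$ has denominator at most $Q$ and $\nms{\omega}_N \leq Q$. Besides \eqref{vmvt} we use the following facts.
\begin{enumerate}[(F1)]
\item There is $C = C(k)$ such that $|f(P)| \geq bN$ implies $P \in \mathfrak{M}(Cb^{-C})$. This is Weyl's inequality in inverse form \cite[Proposition 4.3]{gt}.
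\item On $\mathfrak{M}(Q)$ we have $f(P) = S(P^*)\int_0^N e(\omega(t))\, dt + O(Q^2)$ \cite[Theorem 7.2]{vaughan}.
\item If $P^*$ has denominator $L$, then $S(P^*) \ll L^{-1/k + \vep}$. Also $\int_0^T e(\omega(t))\, dt \ll T(1 + \nms{\omega}_T)^{-1/k}$ \cite[Theorems 7.1 and 7.3]{vaughan}.
\item The series $\mathfrak{S}$ and the integral $\mathfrak{J}$ converge absolutely when the exponent $2D$ is replaced by any even integer greater than $D + 2$ \cite[Theorems 1.3 and 2.4]{ack}.
\end{enumerate}

\subsection{Outline of proof of Theorem \ref{main}}
Suppose that \eqref{cheb} is essentially attained, so that the large values fill about $R = b^{-2D}$ cells. Let $q$ be a small power of $N$ and let $p \approx q$ be prime. If $f(P)$ is large, then the sum is large along some progression modulo $p$. Thus $P(p \cdot + r)$ is a large value for sums of length $N/q$. The point is that \eqref{cells} does not depend on the length, so these shorter large values also fill at most about $R$ cells. We proceed in three steps.

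First we show that, apart from a negligible set, a large sum is spread evenly over the classes modulo $p$, and that $P \mapsto P(p \cdot + r)$ is nearly injective on the large values. The images for different primes must then overlap almost completely. This gives a graph with about $R$ vertices in which each vertex has about $q^2$ edges, labelled by the pairs $(p, r)$.

Next we apply the first step to a bounded number of further primes. This lifts the graph to a much finer scale without increasing the number of vertices. At that scale, a short cycle in the graph forces its vertices to be extremely close to rational polynomials.

Finally we take long walks in the graph. They show that each such polynomial has a large sum along almost a positive proportion of all progressions with a certain large common difference. Two terms of a random progression are nearly independent, so the polynomial lies on a major arc. The relevant major arcs fill only about $b^{-k^2-2}$ cells, and $k^2 + 2 < 2D$ exactly when $k \geq 3$.

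\subsection{Comparison with earlier arguments}
The first step is a relative of efficient congruencing and of its reformulations in \cite{li, glyzk}. It starts from Linnik's lemma, and the groups $H_{\theta, a}$ below are the $p$-adic versions of the boxes on which wave packets have constant modulus. We compare square functions at neighboring scales, as in the high-low method of \cite{gmw}. The strict gain comes from the Johnson bound for polynomials over $\F_p$.

The idea of lifting relations between phases to a large modulus, and then extracting Diophantine information from cycles in a graph labelled by primes, is due to Matom\"aki, Radziwi{\l}{\l} and Tao \cite{mrt}. See also \cite{mrttz, walsh}. In those papers the relations come from the multiplicativity of an arithmetic function. Here they come from near equality in \eqref{cheb}. The shift used to deduce Theorem \ref{asymp} is the one used by Wooley in \cite{inhomcubic, inhom}.

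\subsection{Overview}
The three steps are carried out in Sections \ref{flat}, \ref{lift} and \ref{proofmain}. Corollary \ref{small} and Theorem \ref{asymp} are proved in Section \ref{circle}.

\section{Large values and congruence classes}\label{flat}
Fix $0 < \kappa < 1$, an interval $I$ of at most $N$ integers, and a prime $p$. Define $J$ by $p^J \leq N < p^{J+1}$. Implied constants in this section may depend on $k$, $\kappa$ and $J$, so we may assume that $p$ is large.

For a class $\theta$ modulo $p^c$ and $a \geq c$, let
$$G_{\theta, a}(P) := \frac{p^{a + c}}{N^2} \sum_{\substack{\xi \bmod p^a\\ \xi \subset \theta}} |f_{I \cap \xi}(P)|^2.$$
When $c = 0$ we write $G_a$. In particular $G_0 = |f_I|^2/N^2$. The \emph{children} of $\theta$ are the $p$ classes $r \subset \theta$ modulo $p^{c+1}$. We have
\begin{equation}\label{Gprop}
G_{\theta, a} \leq G_{\theta, a + 1}, \qquad G_{\theta, a} \leq 4 \ \ (a \leq J), \qquad G_{\theta, a} = \frac{1}{p}\sum_{r} G_{r, a} \ \ (a > c),
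\end{equation}
where the first inequality is Cauchy--Schwarz and the sum is over the children of $\theta$. The goal of this section is the following.

\begin{prop}\label{flatprop}
There is $J_0 = J_0(k, \kappa)$ such that for each $J \geq J_0$ there is $0 < \tau \leq 1$ with the following property. Let $b^2 \geq N^{\kappa - 1}$ and $1 \leq \Delta \leq N$. One can remove from $\{|f_I| \geq bN\}$ a set of measure $\ll \Delta^{-\tau}N^{-D+\vep}b^{-2D}$ so that $G_k \leq \Delta b^2$ on what remains, and so that what remains meets each coset of $B_p$ in $\ll \Delta^k$ points.
\end{prop}

Identifying $\theta$ with an integer representative, define the finite group
$$H_{\theta, a} := \Big\{\sum_{j = 1}^k \beta_j (t - \theta)^j : \beta_j \in p^{-a - (j-1)c}\Z\Big\}\Big/\PZ.$$
The condition says that $p^{a-c}\beta(\theta + p^c s)$ has integer coefficients as a polynomial in $s$, so it does not depend on the representative. If $\beta \in H_{\theta, a}$, then $e(\beta(n))$ is constant on each class $\xi \subset \theta$ modulo $p^a$. Thus $|f_{I \cap \xi}|$ and $G_{\theta, a}$ are invariant under $H_{\theta, a}$. If $r$ is a child of $\theta$ and $a > c$, then $H_{\theta, a}$ has index $p^{D'}$ in $H_{r, a}$.

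\subsection{A consequence of Linnik's lemma}
Call $P$ \emph{broad} if $|f_{I \cap r}(P)| \leq c_k|f_I(P)|$ for every class $r$ modulo $p$. Here $c_k > 0$ is a sufficiently small constant.

\begin{lemma}\label{ball}
Let $A \geq 1$. A coset of $p^{-A}\PZ/\PZ$ on which $G_A \leq \sigma$ contains $\ll (\sigma/\sigma_0)^k$ broad points with $G_0 \geq \sigma_0$.
\end{lemma}
\begin{proof}
Write $z_r = f_{I \cap r}$, and let $\sum^*$ run over $k$-tuples of distinct classes modulo $p$. At a broad point,
\begin{equation}\label{broad}
|f_I|^{2k} \ll \Big|\sum\nolimits^* z_{r_1} \cdots z_{r_k}\Big|^2 + \sum\nolimits^* |z_{r_1} \cdots z_{r_k}|^2.
\end{equation}
Indeed, if $\sum |z_r|^2$ is at most a small constant times $|f_I|^2$, then Newton's identities show that the first sum has modulus at least $|f_I|^k/2$. Otherwise broadness gives $\max |z_r|^2 \leq (2k)^{-1}\sum|z_r|^2$. The second sum is then at least $(\frac{1}{2}\sum|z_r|^2)^k$.

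Split each $z_r$ into classes $\xi$ modulo $p^A$ and average \eqref{broad} over the coset. By orthogonality, the surviving terms come from pairs of $k$-tuples $(\xi_i)$, $(\xi_i')$ whose entries are distinct modulo $p$ and whose first $k$ power sums agree modulo $p^A$. As $p > k$, we get $\prod(t - \xi_i) \equiv \prod(t - \xi_i') \pmod{p^A}$. Setting $t = \xi_i'$ shows that the two tuples are permutations of each other. The average is therefore
$$\ll \Big(\sum_{\xi}|f_{I \cap \xi}|^2\Big)^k \leq (\sigma N^2 p^{-A})^k.$$
Since the coset has $p^{kA}$ points, the lemma follows.
\end{proof}

\subsection{Refining the congruence class}
For $0 < \lambda < 1$, let
$$\mu(\lambda) := \begin{cases} 0 & \text{if } \lambda \leq 1/(3k),\\ \lambda D' - \min(\lambda, 1 - \lambda) & \text{otherwise.}\end{cases}$$
The key feature of the next lemma is that $\mu(\lambda)$ is strictly smaller than $\lambda D'$.

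\begin{lemma}\label{refine}
Let $0 \leq c \leq A \leq J - k$, let $\theta$ be a class modulo $p^c$, and let $\sigma \gg N^{-1}$ and $K \geq 1$. Let $S(\theta, \sigma, K)$ be the set where
$$G_{\theta, A} \geq \sigma \quad \text{and} \quad G_{\theta, A + i} \leq Kp^{\lambda i}\sigma \quad (1 \leq i \leq k - 1).$$
Then
$$|S(\theta, \sigma, K)| \ll_K N^{\vep}\sigma^{-D}(N/p^A)^{-D}p^{(\mu(\lambda) - D')(A - c)}.$$
\end{lemma}
\begin{proof}
We use downward induction on $c$. When $c = A$, the sum $f_{I \cap \theta}$ is a Weyl sum of length $\ll N/p^A$ in the polynomial $P(p^A \cdot + \theta)$, and the bound follows from \eqref{vmvt}. Suppose now that $c < A$.

\emph{Step 1: pigeonholing.} Let $P \in S(\theta, \sigma, K)$. Discard the children $r$ with $G_{r, A} < \sigma/4$, and those with $G_{r, A + i} > 2kKp^{\lambda i}G_{r, A}$ for some $i$. By \eqref{Gprop} they contribute at most $3\sigma/4$ to the average of $G_{r, A}$. Hence there are powers of two $n \leq p$ and $\sigma_0 \leq \cdots \leq \sigma_{k-1}$ such that at least $n$ children satisfy
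\begin{equation}\label{type}
\sigma_i \leq G_{r, A + i}(P) < 2\sigma_i \qquad (0 \leq i \leq k - 1).
\end{equation}
Writing $x := p/n$, we may also arrange that
$$\sigma_0 \gg \sigma, \qquad \sigma_0 \gg N^{-\vep}x\sigma, \qquad \sigma_i \ll p^{\lambda i}\sigma_0.$$
There are $\ll N^{\vep}$ choices for these parameters. We fix one and let $S$ be the corresponding set of $P$. A child satisfying \eqref{type} has $P \in S(r, \sigma_0, K')$ with $K' \ll K$. Put $L_i := 2\sigma_{i+1}/\sigma_i \geq 2$, so that
\begin{equation}\label{Lprod}
L_0 \cdots L_{j-1} \ll p^{\lambda j} \qquad (1 \leq j \leq k - 1).
\end{equation}

\emph{Step 2: a list of polynomials over $\F_p$.} Fix $0 \leq i \leq k - 2$, put $a = A + i$, and fix a coset $P_0 + H_{\theta, a + 1}$. To $\beta \in H_{\theta, a + 1}$ attach
$$Y(s) := \frac{d}{ds}\, p^{a + 1 - c}\beta(\theta + p^c s) \bmod p.$$
This identifies the cosets of $H_{\theta, a}$ inside $P_0 + H_{\theta, a + 1}$ with the polynomials of degree at most $k - 1$ over $\F_p$. We identify the child $\theta + p^c r$ with $r \in \F_p$. Since $a > c$, for every integer $\xi$ in this child Taylor's formula gives
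$$\beta(\xi + p^a m) - \beta(\xi) \equiv Y(r)m/p \pmod 1.$$
So $G_{r, a}(P_0 + \beta)$ depends only on $y = Y(r)$. By Plancherel's theorem on $\F_p$, its sum over $y \in \F_p$ is $G_{r, a + 1}(P_0)$.

Call $(r, y)$ \emph{admissible} if $G_{r, a + 1}(P_0) < 2\sigma_{i+1}$ and the corresponding value of $G_{r, a}$ is at least $\sigma_i$. There are at most $pL_i$ admissible pairs. Let $\mathcal{L}$ be the list of those $Y$ whose graph contains at least $n$ admissible pairs. The polynomial attached to any point of $S$ in our coset lies in $\mathcal{L}$. We need two facts about this list.

First, for any $r_0 \in \F_p$, a residue class modulo $(s - r_0)^{i+1}$ contains
\begin{equation}\label{interp}
\ll (xL_i)^{k - 1 - i}
\end{equation}
members of $\mathcal{L}$. This is trivial if $n < 2k$. Otherwise, a polynomial in the class is determined by its values at $k - 1 - i$ points other than $r_0$, and each member of $\mathcal{L}$ supplies $\gg n^{k-1-i}$ such sets of admissible pairs.

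Second, call $i$ \emph{sparse} if $x^2L_i \leq p/(4k^2)$, that is, if $xL_i \leq n/(4k^2)$. In this case $\#\mathcal{L} \leq 2xL_i$. Otherwise we could take $m = \lfloor 2xL_i \rfloor + 1 \leq n/k$ members. Two of them agree at no more than $k - 1$ points, so their graphs would contain at least $mn/2 > pL_i$ admissible pairs. It follows that for sparse $i$, a given member of $\mathcal{L}$ agrees with some other member at no more than $n/(2k)$ points.

\emph{Step 3: passing to a child.} Say that a child $r_0$ is \emph{good} for $P \in S$ if it satisfies \eqref{type} and if, for every sparse $i$, the polynomial attached to $P$ differs at $r_0$ from all other members of its list. Each $P \in S$ has at least $n/2$ good children.

Fix $r_0$ and consider the groups $K_i := H_{r_0, A} \cap H_{\theta, A + i}$. They increase from $K_0 = H_{\theta, A}$ to $K_{k-1} = H_{r_0, A}$. When we expand about a point of $r_0$, the group $K_i$ is given by
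$$\beta_j \in p^{-A - (j-1)c - \min(i, j - 1)}\Z.$$
So the cosets of $K_i$ in one coset of $K_{i+1}$ correspond to distinct polynomials $Y$ that are congruent modulo $(s - r_0)^{i+1}$. The number of these cosets containing a point for which $r_0$ is good is bounded by \eqref{interp}, and it is at most one if $i$ is sparse. Hence in each coset of $H_{r_0, A}$, the points for which $r_0$ is good lie in at most
$$W \ll \prod_{i \text{ not sparse}} (xL_i)^{k - 1 - i}$$
cosets of $H_{\theta, A}$. We claim that
\begin{equation}\label{Wbound}
W \ll x^{D - 1}p^{\mu(\lambda)}.
\end{equation}
By \eqref{Lprod} we always have
$$W \ll x^{D'}\prod_{j = 1}^{k-1}(L_0 \cdots L_{j-1}) \ll x^{D'}p^{\lambda D'},$$
and we note that $D - 1 = D' + (k - 1)$.

Suppose that $\lambda \leq 1/(3k)$. If every $i$ is sparse, then $W \ll 1$. If not, then $x \gg p^{1/3}$ by \eqref{Lprod}, and so $p^{\lambda D'} \ll x^{k-1}$.

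Suppose that $\lambda > 1/(3k)$. If $0$ is sparse, then
$$W \ll x^{D'}\prod_{j = 2}^{k-1}(L_1 \cdots L_{j-1}) \ll x^{D'}p^{\lambda(D' - 1)}.$$
If $0$ is not sparse, then $x^{k-1} \geq x^2 \gg p^{1 - \lambda}$. This proves \eqref{Wbound} in all cases.

Since $S(r_0, \sigma_0, K')$ is invariant under $H_{r_0, A}$, we conclude that
$$|S| \leq \frac{2}{n}\sum_{r_0} Wp^{-D'}|S(r_0, \sigma_0, K')| \ll x^Dp^{\mu(\lambda) - D'}\max_{r_0}|S(r_0, \sigma_0, K')|.$$
The induction hypothesis and the bound $\sigma_0 \gg N^{-\vep}x\sigma$ complete the proof.
\end{proof}

\subsection{Choosing the scale}
\begin{proof}[Proof of Proposition \ref{flatprop}]
Write $V = N^{-D+\vep}b^{-2D}$. By \eqref{vmvt} applied to each class modulo $p$, the points with $|f_I| \geq bN$ that are not broad have measure $\ll p^{1-D}V$. The points with $G_0 \geq \Delta^{1/2}b^2$ have measure $\ll \Delta^{-D/2}V$. We remove both sets.

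Divide the rest into $\ll N^{\vep}$ parts according to the powers of two $\sigma_a$ with $\sigma_a \leq G_a < 2\sigma_a$, for $0 \leq a \leq J$. Put $u_a := \log_p(\sigma_a/\sigma_0)$. Then
$$0 = u_0 \leq u_1 \leq \cdots \leq u_J \leq (1 - \kappa)(J + 1) + 1.$$
Suppose that $1 \leq A \leq J - k$ and that $u_{A+i} - u_A \leq \lambda i$ for $1 \leq i \leq k - 1$. Lemma \ref{refine} with $c = 0$, followed by Lemma \ref{ball}, shows that the part has measure
\begin{equation}\label{part}
\ll (\sigma_A/\sigma_0)^kp^{-kA} \cdot N^{\vep}\sigma_A^{-D}(N/p^A)^{-D}p^{(\mu(\lambda) - D')A} \ll p^{\mu(\lambda)A - D'u_A}V.
\end{equation}

Choose $\gamma > 0$ with $(1 + \gamma)(1 + k)^{\gamma} \leq 1 + \kappa/(8D')$, and let
$$\Phi(a) := (1 - \kappa/2)\,a\,(a/J)^{\gamma}.$$
Choose $J_0 \geq 3k$ so that for $J \geq J_0$ we have $\Phi(2k) \leq 1/(3k)$ and $\Phi(J - k) > (1 - \kappa)(J + 1) + 1$.

Suppose first that $u_a > \Phi(a)$ for some $a$. Let $A$ maximize $u_a - \Phi(a)$, so that $1 \leq A \leq J - k$. Put $\lambda_A = \Phi(A)/A$ and $\lambda = (1 + \kappa/(8D'))\lambda_A$. Then $\lambda \leq 1 - \kappa/4$ and
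$$u_{A+i} - u_A \leq \Phi(A + i) - \Phi(A) \leq i\,\Phi'(A + k) \leq \lambda i.$$
Since $u_A > \lambda_AA$ and $\min(\lambda, 1 - \lambda) \geq \kappa\lambda_A/4$, the exponent of $p$ in \eqref{part} is at most
$$A\big(D'(\lambda - \lambda_A) - \min(\lambda, 1 - \lambda)\big) \leq -\kappa\Phi(A)/8 \leq -\kappa\Phi(1)/8.$$
We remove all such parts.

In every other part $u_{2k} \leq 1/(3k)$, so \eqref{part} holds with $A = k$ and $\mu(\lambda) = 0$. If such a part contains a point with $G_k > \Delta b^2$, then $p^{u_k} \gg \Delta^{1/2}$. Its measure is then $\ll \Delta^{-D'/2}V$, and we remove these parts too.

Since $\Delta < p^{J+1}$, the total measure removed is $\ll \Delta^{-\tau}V$ for some $\tau > 0$. The remaining points are broad and have $G_k \leq \Delta b^2$. Lemma \ref{ball} with $A = k$ gives the last assertion.
\end{proof}

We need a version that is stable under small perturbations. Fix a large constant $K_0 = K_0(k)$. Call $P \in E_T(b)$ \emph{$\Delta$-crowded at $p$} if more than $\Delta$ points of $P + B_p$ lie within $\nms{\cdot}_T$-distance $K_0$ of $E_T(b)$.

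\begin{cor}\label{crowd}
Let $b \geq T^{-1/2 + \kappa}$ and $1 \leq \Delta \leq T$. Suppose that $p^J \leq 3T < p^{J+1}$ with $J \geq J_0$. Then the points of $E_T(b)$ that are $\Delta$-crowded at $p$ have measure $\ll \Delta^{-\tau'}T^{-D+\vep}b^{-2D}$, where $\tau' = \tau'(k, \kappa, J) > 0$.
\end{cor}
\begin{proof}
We may assume that $\Delta$ is large. By \eqref{stable}, the $K_0$-neighborhood $E'$ of $E_T(b)$ is covered by the sets $\{|f_I| \gg bT/\log T\}$ with $I \subset [-T, T]$ dyadic. Put $\Delta_2 = \Delta^{1/(2k)}$ and $\Delta_1 = \Delta_2^{\tau/2}$. By \eqref{vmvt}, the sets with $\#I \leq T/\Delta_1$ have total measure $\ll \Delta_1^{1-D}T^{-D+\vep}b^{-2D}$. We remove them. To each of the other $O(\Delta_1)$ sets we apply Proposition \ref{flatprop} with $N = 3T$ and parameter $\Delta_2$.

In all we remove measure $\ll \Delta_2^{-\tau/2}T^{-D+\vep}b^{-2D}$. What is left of $E'$ meets each coset of $B_p$ in at most $O(\Delta_1\Delta_2^k) \leq \Delta/2$ points. So in a coset that contains more than $\Delta$ points of $E'$, at least half of these points were removed. The corollary follows.
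\end{proof}

\section{Lifting to a large modulus}\label{lift}
Fix $0 < \eta < 1/2$, and let $\rho = \rho(k) > 0$ be a small constant. In this section and the next we assume that $N$ is large and that
\begin{equation}\label{assume}
N^{-1/2+\eta} \leq b \leq N^{-\rho}, \qquad |\{|f| \geq bN\}| \geq N^{-D-\delta}R, \qquad R := b^{-2D}.
\end{equation}
We will reach a contradiction when $\delta$ is small enough in terms of $k$ and $\eta$. We write $X \lsm Y$ if $X \ll N^{C\delta}Y$ with $C$ depending only on $k$ and $\eta$. This notation absorbs all factors $N^{\vep}$.

Let $q := N^{\nu}$ and $M := 2N/q$, and put
$$E_0 := E_{2N}(b/2), \qquad E_1 := E_M(b/16).$$
Here $0 < \nu \leq \eta/10$ is fixed. We take it so small that Proposition \ref{flatprop} applies to $f$, and Corollary \ref{crowd} applies to $E_0$ and $E_1$, with $\kappa = \eta/2$ and for all primes in $(q, 4q]$. The letter $p$ will denote a prime in $(q, 2q]$ and $\ell$ a prime in $(2q, 4q]$. A \emph{label} is a pair $(p, r)$ with $0 \leq r < p$.

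\subsection{Two primes}
Given $\Delta$, let $Z(p, r, \ell)$ be the set of $z \in E_1$ that are not $\Delta$-crowded at $p$ and can be written as $z = x(\ell \cdot)$, where
$$x \in E_0, \qquad y := x(p \cdot + \ell r) \in E_1,$$
and neither $x$ nor $y$ is $\Delta$-crowded at $\ell$.

\begin{lemma}\label{two}
There is $\Delta \lsm 1$ such that $\sum_{0 \leq r < p}|Z(p, r, \ell)| \gtrsim qM^{-D}R$ for all $p$ and $\ell$.
\end{lemma}
\begin{proof}
By Proposition \ref{flatprop}, on at least half of $\{|f| \geq bN\}$ we have $G_1 \lsm b^2$ for both of the primes $p$ and $\ell$. For such $P$, the Cauchy--Schwarz inequality shows that $\gtrsim p$ classes modulo $p$ carry a sum of modulus at least $bN/(2p)$. The same holds for $\ell$. So $\gtrsim p\ell$ of the integers $v + \ell r$, with $0 \leq v < \ell$ and $0 \leq r < p$, lie in such a class for both primes. For these, $x = P(\cdot + v)$ belongs to
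$$X_r := \{x \in E_0 : x(\ell \cdot) \in E_1,\ x(p \cdot + \ell r) \in E_1\}.$$
Translation preserves measure, so $\sum_r |X_r| \gtrsim qN^{-D}R$.

By Corollary \ref{crowd}, this bound survives the removal of all $x$ that are $\Delta_0$-crowded at $p$ or at $\ell$, for a suitable $\Delta_0 \lsm 1$. On what remains, the maps $x \mapsto z$ and $x \mapsto y$ are at most $\Delta_0$-to-one. Their kernels have order $\asymp q^D$, so the remaining points that map into a given set $U$ have measure $\ll \Delta_0q^{-D}|U|$. Apply Corollary \ref{crowd} to $E_1$, with $\Delta$ a sufficiently large fixed power of $\Delta_0N^{\delta}$. It shows that we may also remove the $x$ for which $z$ is $\Delta$-crowded at $p$ or $y$ is $\Delta$-crowded at $\ell$. Finally take $U = Z(p, r, \ell)$.
\end{proof}

\subsection{The graph}
Fix an integer $m$ with $q^m \geq N^D$, put $H := (2q)^{2mk^2 + 1}$, and fix an integer $n_0 \geq 2$ with $q^{n_0} \geq H^5$. Both integers can be chosen to depend only on $k$ and $\eta$.

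\begin{lemma}\label{graph}
There are an integer $\Lambda \geq H^5$ and a bipartite multigraph with vertex sets $\mathcal{A}, \mathcal{B} \subset \cP$ and labelled edges such that, with $T := \Lambda M$, the following hold.
\begin{enumerate}[(a)]
\item There are $\lsm R$ vertices and $\gtrsim q^2R$ edges.
\item Each label occurs $\lsm 1$ times at each vertex.
\item If an edge labelled $(p, r)$ joins $P \in \mathcal{A}$ to $Q \in \mathcal{B}$, then
$$P(p \cdot + \Lambda r) \in Q + \PZ + O_{T/q}(1).$$
\item If $P \in \mathcal{A}$, then $P(\Lambda \cdot) \in E_1$. For each $M$-cell, there are $O(q^2)$ edges whose endpoint $P \in \mathcal{A}$ has $P(\Lambda \cdot)$ in that cell.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F(p, r, z)$ count the primes $\ell$ with $z \in Z(p, r, \ell)$. We have $|E_1| \lsm M^{-D}R$ by \eqref{cells}. Lemma \ref{two} and H\"older's inequality then give
$$\sum_{p, r}\int_{E_1} F^{n_0} \gtrsim q^{n_0 + 2}M^{-D}R.$$
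Tuples with a repeated prime contribute $\lsm q^{n_0 + 1}M^{-D}R$. Hence there are distinct primes $\ell_1, \ldots, \ell_{n_0}$ with
$$\sum_{p, r}\Big|\bigcap_i Z(p, r, \ell_i)\Big| \gtrsim q^2M^{-D}R.$$
Put $\Lambda := \prod \ell_i$ and $\Lambda_i := \Lambda/\ell_i$.

For each label $(p, r)$ and each $M$-cell that meets $\bigcap_i Z(p, r, \ell_i)$, choose one point $z$ of this intersection in the cell. Let $x_i$ and $y_i$ be as in the definition of $Z(p, r, \ell_i)$. By the Chinese remainder theorem, applied to each coefficient, there is $P \in \T$ with $P(\Lambda_i \cdot) = x_i$ for all $i$. Setting $Q = P(p \cdot + \Lambda r)$, we have
$$P(\Lambda \cdot) = z, \qquad Q(\Lambda_i \cdot) = y_i, \qquad Q(\Lambda \cdot) = z(p \cdot + r).$$
Draw an edge labelled $(p, r)$ from the $T$-cell of $P$ to the $(T/q)$-cell of $Q$. Represent each vertex by a lift to $\cP$ of one of the points $P$, or $Q$, that gave rise to it. There are $\gtrsim q^2R$ edges. Properties (c) and (d) follow from the construction, and so does (b) at the vertices of $\mathcal{A}$.

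To count $\mathcal{A}$, consider the points $P$ for which $z$ lies in a given $M$-cell, and fix one of them, $P^0$. Any other has the form
$$P = P^0 + \sum_i \beta_i + O_T(1), \qquad \beta_i(\ell_i \cdot) = 0 \text{ in } \T.$$
Therefore $x_i = x_i^0 + \beta_i(\Lambda_i \cdot) + O_N(1)$. Here $\beta_i(\Lambda_i \cdot)$ lies in $B_{\ell_i}$ and determines $\beta_i$. Since $x_i^0$ is not $\Delta$-crowded at $\ell_i$, there are at most $\Delta$ possibilities for each $\beta_i$. So these points $P$ lie in $\ll \Delta^{n_0}$ of the $T$-cells, and \eqref{cells} gives $\#\mathcal{A} \lsm R$.

To count $\mathcal{B}$, sort the points $Q$ by the $M$-cell of $y_1$. Within one such class we have $Q = Q^0 + \sum_{i \geq 2}\beta_i + O_{T/q}(1)$, again with $\beta_i(\ell_i \cdot) = 0$. Hence $y_i = y_i^0 + \beta_i(\Lambda_i \cdot) + O_M(1)$ for $i \geq 2$. Since $y_i^0$ is not $\Delta$-crowded at $\ell_i$, we get $\#\mathcal{B} \lsm R$ in the same way.

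Finally, suppose that two edges with the same label $(p, r)$ meet at a vertex of $\mathcal{B}$. Then $z(p \cdot + r) = z^0(p \cdot + r) + O_{M/q}(1)$, so $z = z^0 + \beta + O_M(1)$ with $\beta \in B_p$. Since $z^0$ is not $\Delta$-crowded at $p$, the point $z$ lies in one of $O(\Delta)$ cells. This proves (b).
\end{proof}

\subsection{Cycles and rational approximation}
By repeatedly deleting vertices of small degree, we pass to a subgraph $\Gamma_0$ with $\gtrsim q^2R$ edges in which every degree is $\gtrsim q^2$. A \emph{step} leaves a vertex $P \in \mathcal{A}$ along an edge labelled $(p, r)$ and returns to a vertex $P' \in \mathcal{A}$ along an edge labelled $(p', r')$. Writing $g(t) = pt + \Lambda r$ and $g'(t) = p't + \Lambda r'$, we have
\begin{equation}\label{step}
P \circ g - P' \circ g' \in \PZ + O_{T/q}(1).
\end{equation}
Consider a walk of $n = O(1)$ steps from $P$ to $P_n$. Put
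$$w := g_1 \circ (g_1')^{-1} \circ \cdots \circ g_n \circ (g_n')^{-1}.$$
Then $w(t) = (dt + \Lambda v)/d'$, where $d = \prod p_i$, $d' = \prod p_i'$, and
\begin{equation}\label{vdef}
v = \sum_{i = 1}^n (p_i'r_i - p_ir_i')\prod_{j < i}p_j\prod_{j > i}p_j' \ll q^{n+1}.
\end{equation}
Iterating \eqref{step} gives
\begin{equation}\label{walk}
P_n \in P \circ w + (d')^{-k}\PZ + O_T(1).
\end{equation}

\begin{lemma}\label{rational}
Every vertex $P \in \mathcal{A}$ of $\Gamma_0$ can be written as $P = P^* + \omega$, where $P^*$ has denominator at most $H$ and $\nms{\omega}_T \leq H$.
\end{lemma}
\begin{proof}
By Lemma \ref{graph}(b), the edges at each vertex involve $\gtrsim q$ different primes. So walks of $m$ steps from $P$ realize $\gtrsim q^{2m}$ sequences of $2m$ distinct primes, and hence $\gtrsim q^{2m}$ ratios $d/d'$. Since $\#\mathcal{A} \lsm R \leq q^m$, two walks with different ratios end at the same vertex. Following one and returning along the other gives a closed walk of $2m$ steps with $d \neq d'$.

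Let $\mathcal{W}$ be the linear map $P \mapsto P - P \circ w$ on $\cP$ for this closed walk. By \eqref{walk},
$$\mathcal{W}P = \zeta + O_T(1), \qquad \zeta \in (d')^{-k}\PZ.$$
In the monomial basis, $(d')^k\mathcal{W}$ is a triangular integer matrix. Its diagonal entries $(d')^{k-j}((d')^j - d^j)$ are nonzero and have modulus at most $(2q)^{2mk}$. Thus $P^* := \mathcal{W}^{-1}\zeta$ has denominator at most $H$. In the basis $(t/T)^j$, the entries of $\mathcal{W}$ are $O(1)$, and its diagonal entries have modulus at least $(d')^{-k}$. Therefore $\nms{P - P^*}_T \ll (d')^{k^2}$, which proves the lemma.
\end{proof}

Fix such a decomposition at each vertex. In \eqref{step}, the polynomial $P^* \circ g - P'^* \circ g'$ has denominator at most $H^2$ and lies in $\PZ + O_{T/q}(H)$. Since $T/q \geq H^5$, it lies in $\PZ$. The remaining part $\omega \circ g - \omega' \circ g'$ has coefficients that are too small to be close to a nonzero integer. So \eqref{step} splits into
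\begin{equation}\label{split}
P^* \circ g \equiv P'^* \circ g' \pmod{\PZ}, \qquad \omega \circ g - \omega' \circ g' = O_{T/q}(1).
\end{equation}

Only $O(1)$ primes $p$ divide the denominator of a given $P^*$. Delete all edges at $P$ that involve one of these primes. This removes $\lsm qR$ edges. Then pass once more to a subgraph $\Gamma$ with $\gtrsim q^2R$ edges and all degrees $\gtrsim q^2$.

Along an edge of $\Gamma$, the map $g$ is invertible modulo the denominator $L$ of $P^*$, so $P^* \circ g$ also has denominator $L$. Hence $L$ is constant along any walk in $\Gamma$ and is coprime to $d'$. By \eqref{split},
\begin{equation}\label{exact}
P_n^* \equiv P^* \circ \overline{w} \pmod{\PZ}, \qquad \omega_n = \omega \circ w + O_T(1).
\end{equation}
Here $\overline{w}(t) = \overline{d'}(dt + \Lambda v)$, and $\overline{d'}$ is an inverse of $d'$ modulo $L$.

\section{Proof of Theorem \ref{main}}\label{proofmain}
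\subsection{Counting major arcs}
Let $\mathfrak{N}_T(U)$ be the set of $P^* + \omega \in \T$ with $P^*$ rational and
$$L'\Big(1 + \max_{j \geq 2}T^j|\omega_j|\Big) \leq U.$$
Here $\omega_j$ is the coefficient of $t^j$ in $\omega$, and $L'$ is the least common denominator of the coefficients of $t^2, \ldots, t^k$ in $P^*$. No condition is placed on the linear coefficient.

\begin{lemma}\label{count}
For $U \geq 1$ and $0 < b \leq 1$ we have
$$|\mathfrak{N}_N(U) \cap \{|f| \geq bN\}| \ll N^{-D}U^kb^{-2}.$$
Moreover, $\mathfrak{N}_T(U) \cap E_T(b)$ meets $\ll T^{\vep}U^kb^{-2}$ of the $T$-cells.
\end{lemma}
\begin{proof}
The projection of $\mathfrak{N}_T(U)$ to $(\alpha_2, \ldots, \alpha_k)$ has measure
$$\ll T^{1-D}\sum_{L' \leq U}(L')^{k-1}(U/L')^{k-1} \leq T^{1-D}U^k.$$
With these coefficients fixed, Parseval's identity shows that $|f| \geq bN$ for a set of $\alpha_1$ of measure at most $b^{-2}N^{-1}$. This gives the first claim. For the second, use $\int (f_T^*)^2\, d\alpha_1 \ll T^{1+\vep}$, which follows by dyadic decomposition. By \eqref{stable}, the cells in question lie in $\mathfrak{N}_T(O(U)) \cap E_T(b')$ with $b' \gg b$.
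\end{proof}

\subsection{Averaging over progressions}
We return to the setting of Section \ref{lift}.

\begin{lemma}\label{major}
There is $U \lsm b^{-k}$ such that $P(\Lambda \cdot) \in \mathfrak{N}_M(U)$ for every vertex $P \in \mathcal{A}$ of $\Gamma$.
\end{lemma}
\begin{proof}
Let $L \leq H$ be the denominator of $P^*$. Put $z^* = P^*(\Lambda \cdot)$ and $\Omega = \omega(\Lambda \cdot)$, so that $P(\Lambda \cdot) = z^* + \Omega$ and $\nms{\Omega}_M \leq H$. Fix $n = O(1)$ with $q^n \geq H^4$.

\emph{Step 1: walks give many progressions.} The walks of $n$ steps from $P$ in $\Gamma$ realize $\gtrsim q^{4n}$ sequences of labels. Only $O(q^{4n-1})$ sequences repeat a prime, and we discard these. Fix $p_1', \ldots, p_n'$, and hence $d'$, so that $\gtrsim q^{3n}$ sequences remain.

Each pair $(d, v)$ comes from $O(q^{n-1})$ of these sequences. Indeed, $d$ determines $p_1, \ldots, p_n$ up to order. Suppose that $r_1', \ldots, r_{n-1}'$ are also given. By \eqref{vdef}, the residue of $v$ modulo $p_1$ determines $r_1$. Subtracting the first term and dividing by $p_1$, we determine $r_2$ in the same way, and so on. At the end we know $p_n'r_n - p_nr_n'$, which determines both $r_n$ and $r_n'$. So the walks produce $\gtrsim q^{2n+1}$ pairs $(d, v)$, all with $d \asymp q^n$ and $v \ll q^{n+1}$.

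For $a_0, c_0 \in \Z/L\Z$ and real $a, c$, put
$$F(a_0, c_0, a, c) := f_M^*\big(z^*(a_0 \cdot + c_0) + \Omega(a \cdot + c)\big).$$
Every walk ends at a vertex with $P_n(\Lambda \cdot) \in E_1$. By \eqref{exact} and \eqref{stable}, each of our pairs satisfies
$$F(\overline{d'}d,\ \overline{d'}v,\ d/d',\ v/d') \gg bM.$$
Cut the range of $(d, v)$ into squares of side $L$. On each square, $(\overline{d'}d, \overline{d'}v)$ runs once over $(\Z/L\Z)^2$. Meanwhile $(d/d', v/d')$ moves by $O(L/d')$, which changes $\Omega(a \cdot + c)$ by only $O_M(1)$. Using \eqref{stable} again, we find a constant $K$ such that
\begin{equation}\label{lower}
\operatorname{Avg} F^2 \gtrsim b^2M^2.
\end{equation}
The average is over $a_0, c_0 \in \Z/L\Z$, $a \in [K^{-1}, K]$ and $|c| \leq Kq$.

\emph{Step 2: an upper bound for the average.} Let
$$\varphi := e(z^*) = \sum_{\xi \bmod L}\wh{\varphi}(\xi)e(\xi \cdot/L), \qquad \psi := e(\Omega)1_{[-2KM, 2KM]}.$$
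Detecting the interval in $f_M^*$ by its Fourier transform gives
$$F \ll \int_{-1/2}^{1/2}\Big|\sum_{y \in \Z}\varphi(a_0y + c_0)\psi(ay + c)e(\vartheta y)\Big|\min(M, |\vartheta|^{-1})\, d\vartheta.$$
Let $V(\vartheta)$ be the mean square of the inner sum. By Minkowski's inequality, $\operatorname{Avg}F^2 \lsm \sup_{\vartheta}V(\vartheta)$.

Apply Parseval's identity in $c_0$. Then apply Poisson summation in $y$ and Parseval's identity in $c$, over periods of length $a$. If $\xi$ has order $g$ in $\Z/L\Z$, then $a_0\xi/L$ is uniformly distributed on $g^{-1}\Z/\Z$. We obtain
$$V(\vartheta) \ll \sum_{g \mid L}\ \sum_{\xi \text{ of order } g}|\wh{\varphi}(\xi)|^2\,\frac{1}{g}\sum_{j \in \Z}\int_{1/K}^{K}\Big|\wh{\psi}\Big(\frac{j/g - \vartheta}{a}\Big)\Big|^2\, da.$$
For at most one $j$ is $s_j := |j/g - \vartheta|$ smaller than $1/(2g)$, and we bound that integral by $O(\nms{\wh{\psi}}_{\infty}^2)$. For any other $j$, the integral is
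$$\ll s_j^{-1}\int_{|u| \asymp s_j}|\wh{\psi}(u)|^2\, du.$$
For each $u$, the sum of $s_j^{-1}$ over those $j$ with $s_j \geq 1/(2g)$ and $s_j \asymp |u|$ is $O(g)$. So these $j$ contribute $\ll g\nms{\psi}_2^2 \ll gM$ in total.

Now $\sum_{\xi}|\wh{\varphi}(\xi)|^2 = 1$, at most $g$ frequencies have order $g$, and $L$ has $\lsm 1$ divisors. It follows that
$$\operatorname{Avg}F^2 \lsm M + \nms{\wh{\varphi}}_{\infty}^2\nms{\wh{\psi}}_{\infty}^2.$$
Since $b^2M \geq N^{\eta}$, comparison with \eqref{lower} gives
$$\nms{\wh{\varphi}}_{\infty}\nms{\wh{\psi}}_{\infty} \gtrsim bM.$$
Passing to Fourier coefficients changes only the linear terms of $z^*$ and $\Omega$. So (F3) yields $L'(1 + \max_{j \geq 2}M^j|\Omega_j|) \lsm b^{-k}$, as required.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $N$ is large and that $\eta < 1/2$. Suppose first that $b \geq N^{-\rho}$, where $\rho$ is small in terms of the constant in (F1). If $|f(P)| \geq bN$, then (F1) and (F2) give
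$$\Big|S(P^*)\int_0^Ne(\omega(t))\, dt\Big| \geq \frac{bN}{2}.$$
By (F3), $P \in \mathfrak{N}_N(O(b^{-k-\vep}))$. Lemma \ref{count} bounds the measure of such $P$ by $O(N^{-D}b^{-k^2-2-\vep})$. This suffices, because $k^2 + 2 \leq 2D - 1$.

Now suppose that $b \leq N^{-\rho}$ and that \eqref{assume} holds. By Lemmas \ref{major} and \ref{count}, the points $P(\Lambda \cdot)$ attached to the vertices $P \in \mathcal{A}$ of $\Gamma$ lie in $\lsm b^{-k^2-2}$ of the $M$-cells. By Lemma \ref{graph}(d), $\Gamma$ has $\lsm q^2b^{-k^2-2}$ edges. But it has $\gtrsim q^2b^{-k^2-k}$ edges. Therefore
$$N^{\rho} \leq b^{-(k-2)} \lsm 1,$$
which is false if $\delta$ is small enough. So the measure is at most $N^{-D-\delta}b^{-2D}$. Since $N^{-\delta} \leq b^{2\delta}$, the theorem follows.
\end{proof}

\section{The inhomogeneous Vinogradov system}\label{circle}
In this section the value of $\delta > 0$ may decrease from line to line.

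\begin{proof}[Proof of Corollary \ref{small}]
The part of $\mathfrak{B}$ where $|f| \leq N^{1/2 + \eta/(4D)}$ contributes at most $N^{D - \eta/2}$. Divide the rest dyadically according to $|f| \asymp bN$. By Theorem \ref{main}, each piece contributes $\ll N^Db^{\delta}$. Summing over dyadic $b \leq N^{-\eta}$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asymp}]
Let $Q = N^{1/(10k)}$ and $\mathfrak{m} = \T \setminus \mathfrak{M}(Q)$, and define
$$\mathcal{E}(h) := \int_{\mathfrak{m}}|f|^{2D}e(-\alpha \cdot h)\, d\alpha.$$
The arcs making up $\mathfrak{M}(Q)$ are disjoint and have total measure $\ll Q^{2k+1}N^{-D}$. By (F2), their contribution to $J(N; h)$ is $N^D$ times the product of the truncated singular series and singular integral, with an error $O(Q^{2k+3}N^{D-1})$. Since $2D - 2 > D + 2$, facts (F3) and (F4) show that the truncation errors are $O(Q^{-1/k})$. Hence, uniformly in $h$,
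$$J(N; h) = \mathfrak{S}(h)\mathfrak{J}(h)N^D + \mathcal{E}(h) + O(N^{D-\delta}).$$
By (F1), for any constant $C$ we have $|f| \ll N^{1-\delta}$ outside $\mathfrak{M}(Q/C)$. We may therefore apply Corollary \ref{small} there.

We first prove the second assertion. Let $\mathcal{H}$ be any set of $\lceil N^{\eta} \rceil$ vectors. Choose unimodular $c_h$ with $c_h\mathcal{E}(h) = |\mathcal{E}(h)|$, and put
$$\Theta(\alpha) := \frac{1}{\#\mathcal{H}}\sum_{h \in \mathcal{H}}c_he(-\alpha \cdot h).$$
Then $|\Theta| \leq 1$. By Parseval's identity, the set $\mathfrak{B} \subset \mathfrak{m}$ on which $|\Theta| > N^{-\eta/4}$ has measure at most $N^{-\eta/2}$. By \eqref{vmvt} and Corollary \ref{small},
$$\frac{1}{\#\mathcal{H}}\sum_{h \in \mathcal{H}}|\mathcal{E}(h)| \leq N^{-\eta/4}\int_{\T}|f|^{2D} + \int_{\mathfrak{B}}|f|^{2D} \ll N^{D-\delta}.$$
So $\mathcal{E}(h) \ll N^{D-\delta}$ for all but at most $N^{\eta}$ vectors $h$.

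Now suppose that $(h_1, \ldots, h_{k-1}) \neq 0$. For integers $1 \leq y \leq N^{1/2}$, define $h(y)$ by
$$h_j(y) := \sum_{i = 1}^j\binom{j}{i}h_iy^{j-i}.$$
If $l < k$ is the first index with $h_l \neq 0$, then $h_{l+1}(y) = h_{l+1} + (l+1)h_ly$. So the vectors $h(y)$ are distinct. By the second assertion with $\eta = 1/4$, one of them satisfies $\mathcal{E}(h(y)) \ll N^{D-\delta}$.

Let $\Psi = |f|^{2D}1_{\mathfrak{m}}$. The change of variables $P \mapsto P(\cdot + y)$ gives
$$|\mathcal{E}(h) - \mathcal{E}(h(y))| \leq \int_{\T}|\Psi(P(\cdot + y)) - \Psi(P)|\, d\alpha.$$
The difference between $|f(P(\cdot + y))|$ and $|f(P)|$ is bounded by the moduli of two Weyl sums of length $y$. By H\"older's inequality and \eqref{vmvt}, replacing one by the other costs $\ll N^{D+\vep}(y/N)^{1/2} \ll N^{D-1/5}$.

It remains to consider the points for which exactly one of $P$ and $P(\cdot + y)$ lies in $\mathfrak{m}$. These lie in $\mathfrak{M}(CQ) \setminus \mathfrak{M}(Q/C)$ for some $C = C(k)$. This set has measure $\ll N^{-1}$, so it contributes $\ll N^{D-\delta}$ by Corollary \ref{small}. Hence $\mathcal{E}(h) \ll N^{D-\delta}$, which completes the proof.
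\end{proof}

\end{document}
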